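\documentclass[12pt,twoside]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{im}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\BR}{{\bf R}}
\newcommand{\BC}{{\bf C}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\liep}{\mathfrak{p}}
\newcommand{\lieq}{\mathfrak{q}}
\newcommand{\lien}{\mathfrak{n}}
\newcommand{\liem}{\mathfrak{m}}
\newcommand{\algsl}{\mathfrak{sl}}
\newcommand{\algsp}{\mathfrak{sp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
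\newcommand{\cV}{\mathcal{V}}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\ph}{\varphi}

\begin{document}
\title[Flatness at higher order fixed points]{A criterion for flatness at higher order fixed points of parabolic geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lieg$ be simple and $\liep$ a parabolic subalgebra. We determine
the unipotent isotropies $e^Z$ that force every Cartan geometry of this
type to be flat on an open set with the fixed point in its closure.
They are those for which the Jacobson--Morozov parabolic of $Z$
contains the nilradical of $\liep$. The criterion is satisfied at all
higher order fixed points of irreducible parabolic geometries and of
partially integrable almost CR structures, and it remains sharp for
normal parabolic contact structures. We answer a question of \v Cap and
Melnick on CR structures, in both the smooth and the analytic category.
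We also show that a singular conformal vector field of an analytic
metric of any signature is linearizable unless the metric is
conformally flat.
\end{abstract}
\maketitle

\section{Introduction}

An isometry of a connected Riemannian manifold is determined by its
first jet at a point. The homogeneous models of projective, conformal
and CR geometry, by contrast, have nontrivial flows that are tangent to
the identity at a fixed point. Such flows are hard to reconcile with
curvature. This was shown for projective structures by Nagano and
Ochiai \cite{NO}, and for conformal structures by Frances \cite{F2} and
by Frances and Melnick \cite{FM}.

\v Cap and Melnick \cite{CM} posed the problem for all parabolic
geometries. They obtained flatness on an open set accumulating at a
higher order fixed point in several cases: almost quaternionic
structures, almost-Grassmannian structures of type $(2,n)$ under a
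hypothesis on the torsion or the isotropy, parabolic contact structures
when the differential is trivial, and CR structures with non-null
isotropy.

Melnick and Neusser \cite{MN} then showed that in any irreducible
parabolic geometry the harmonic curvature vanishes along certain curves
through the fixed point. They deduced flatness on an open set when the
set of higher order fixed points is as small or as large as possible.
This settles type $(2,n)$, but not, for instance, isotropy of rank two
in type $(3,n)$. Kruglikov and The \cite{KT2} proved that symmetries are
determined by their first jet at points of nonzero harmonic curvature,
and at all points for non-flat torsion-free geometries, parabolic
contact geometries, and some further classes. They also found a nowhere
flat path geometry with a higher order fixed point \cite{KT1}. Erickson
\cite{E} has recently obtained global results for isolated higher order
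fixed points, including the non-null CR case.

In this article we give one algebraic condition on the isotropy that is
necessary and sufficient for flatness on an open set. The proof of
sufficiency uses neither normality nor the harmonic curvature.

\subsection{Background}

We refer to \cite{CS} for parabolic geometries. Throughout, $G$ is a Lie
group with real simple Lie algebra
$\lieg=\lieg_{-k}\oplus\dots\oplus\lieg_k$, and $P$ is a parabolic
subgroup with Lie algebra $\liep=\lieg_0\oplus\liep_+$. The nilradical
$\liep_+=\oplus_{i>0}\lieg_i$ is the annihilator of $\liep$ under the
Killing form. We write $\lieg_-=\oplus_{i<0}\lieg_i$, and $E$ for the
grading element.

\subsubsection{Cartan geometries}
A \emph{geometry} will mean a smooth Cartan geometry $(M,B,\om)$ of type
$(\lieg,P)$ on a connected manifold, with projection $\pi:B\to M$. For
$Y\in\lieg$, let $\tilde Y$ be the vector field with
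$\om(\tilde Y)\equiv Y$, and let $\exp(b,Y)$ be the image of $b$ under
its time-one flow. The curvature function
$\ka:B\to\Lambda^2\lieg^*\otimes\lieg$ satisfies
\begin{equation}\label{eq.basic}
\begin{gathered}
\om([\tilde Y,\tilde Y'])=[Y,Y']-\ka(Y,Y'),\\
\ka(bp)=p^{-1}\cdot\ka(b)\ \text{ for } p\in P,\qquad
\ka(Y,\cdot)=0\ \text{ for } Y\in\liep .
\end{gathered}
\end{equation}
The geometry is \emph{flat} on an open set $U$ if $\ka$ vanishes on
$\pi^{-1}(U)$. It is \emph{regular} if
$\ka(\lieg_i,\lieg_j)\subset\oplus_{l>i+j}\lieg_l$ for all $i,j$. The
geometric structures named above are equivalent to regular geometries
that are moreover \emph{normal} \cite[ch.~3--4]{CS}. Regularity and
normality are assumed only where stated.

\subsubsection{Triples}
A \emph{triple} $(Z,A,X)$ consists of nonzero elements of $\lieg$ with
$[A,Z]=2Z$, $[A,X]=-2X$ and $[Z,X]=A$. By the Jacobson--Morozov theorem,
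every nonzero nilpotent $Z$ belongs to a triple. If $Z\in\lieg_i$, one
can take $A\in\lieg_0$ and $X\in\lieg_{-i}$. Let $\lieg^{[j]}$ be the
$j$-eigenspace of $\ad A$, and put
$$
\lieq_Z=\bigoplus_{j\geq0}\lieg^{[j]},\qquad
\lien_Z=\bigoplus_{j>0}\lieg^{[j]}=\lieq_Z^\perp .
$$
The \emph{Jacobson--Morozov parabolic} $\lieq_Z$ depends only on $Z$, and
it contains the centralizer of $Z$ (see \cite[ch.~3]{CMcG}).

\subsection{Higher order fixed points and the main questions}

A \emph{local automorphism} is a $P$-equivariant map
$\ph:\pi^{-1}(U)\to B$ preserving $\om$, where $U\subset M$ is open. If
$\ph(b_0)=b_0p$, then $p\in P$ is the \emph{isotropy} of $\ph$ at $b_0$.
The point $x_0=\pi(b_0)$ is a \emph{higher order fixed point} if $p=e^Z$
with $0\neq Z\in\liep_+$.

A \emph{Killing field} is an infinitesimal automorphism, not necessarily
complete. If it vanishes at $x_0$, its isotropy is the value
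$Z\in\liep$ of $\om$ on its lift at $b_0$. Its time-one map is then a
local automorphism with isotropy $e^Z$, so our flatness results for
local automorphisms apply to Killing fields.

We address two questions from \cite{CM}. The first is the last of their
main questions: which isotropies force flatness on an open set with
$x_0$ in its closure? The second is their Question~1: can a partially
integrable almost CR manifold that is not flat have an automorphism with
a higher order fixed point? The answers rest on the following notion.

\begin{definition}
A nonzero nilpotent element $Z\in\liep$ is \emph{dominant} if
$\liep_+\subset\lieq_Z$, or equivalently if $\lien_Z\subset\liep$.
\end{definition}

This condition is invariant under conjugation by $P$. It says that the
base point of the model lies in the set that attracts the generic orbits
of $e^{tZ}$ (see lemma \ref{lem.dynamics}).

\subsection{Results}

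Our main result is theorem \ref{thm.main}. Dominant isotropy forces
flatness on an open set with $x_0$ in its closure. Every other unipotent
isotropy occurs in a regular geometry that is flat on no open set.
Theorem \ref{thm.maximal} adds that, when $\liep$ is maximal, the
curvature of a regular geometry vanishes to infinite order at
\emph{every} higher order fixed point.

Section \ref{sec.applications} evaluates the criterion. It holds at all
higher order fixed points of all irreducible geometries, and, in any
type, for Killing fields with vanishing first jet (theorem
\ref{thm.irreducible}). For normal parabolic contact structures we find
exactly the isotropies that force flatness on an open set (theorem
\ref{thm.contact}). Example \ref{ex.lagrange} shows that flatness on a
full neighborhood, expected in \cite[remark 3.10]{CM}, can fail.

For partially integrable almost CR structures, every higher order fixed
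point forces flatness on an open set, including those with null
isotropy. The answer to Question~1 is no for analytic structures, which
extends the theorem of Beloshapka \cite{B} and Loboda \cite{L} to the
non-integrable case. It is yes for smooth structures, even for real
hypersurfaces (theorem \ref{thm.cr}). Finally, theorem
\ref{thm.conformal} extends the normal form theorem of \cite{FM} for
analytic conformal vector fields from Lorentzian to arbitrary signature.

Two matters are not settled here. Among \emph{normal} geometries, we
prove the necessity of dominance only for contact gradings; for
irreducible geometries there is nothing to prove. Necessity cannot hold
in all types, since many types admit no curved regular normal geometry.
We also do not classify the isotropies that force flatness on a full
neighborhood of $x_0$.

\section{General results}\label{sec.general}

The aim of this section is to prove the following two theorems.

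\begin{theorem}\label{thm.main}
Let $Z\in\liep$ be nonzero and nilpotent.
\begin{enumerate}
\item Suppose $Z$ is dominant. If a geometry has a local automorphism
with isotropy $e^Z$ at $b_0$, then its curvature vanishes to infinite
order at $b_0$, and it is flat on an open set having $\pi(b_0)$ in its
closure.
\item Suppose $Z$ is not dominant. Then there is a regular geometry,
flat on no nonempty open set, with a complete Killing field having
isotropy $Z$ at some point. If the grading is a contact grading and
$Z\in\liep_+$, this geometry can be chosen normal.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm.maximal}
Suppose $\liep$ is a maximal subalgebra of $\lieg$. Then the curvature
of a regular geometry vanishes to infinite order at every higher order
fixed point of a local automorphism. In particular, a real-analytic
regular geometry with such a fixed point is flat.
\end{theorem}

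The new ingredient is proposition \ref{prop.key}. The use of triples to
follow orbits comes from \cite[prop.~2.12]{CM}, and the control of
iterates by short developed curves from \cite{F2}, \cite{FM}; see also
\cite{E}. Deformations supported on orbits that pass near a fixed point
go back to Frances \cite[sec.~6]{F1}; compare the $C^1$ deformations in
\cite{CM2}.

\subsection{Curvature invariants}

Let $\cA_+$ be the algebra of functions on $B$ generated by all
$$
\tilde Y_1\cdots\tilde Y_m\,\ell(\ka),\qquad
m\geq0,\quad Y_i\in\lieg,\quad \ell\in(\Lambda^2\lieg^*\otimes\lieg)^*,
$$
and let $\cA=\BR+\cA_+$. Both algebras are stable under every
$\tilde Y$, and their elements are invariant under local automorphisms.
The curvature vanishes to infinite order at $b$ exactly when all of
$\cA_+$ vanishes at $b$.

Let $Y\in\liep$ act on $\cA$ by $\tilde Y$. By \eqref{eq.basic}, the
displayed function depends $\liep$-equivariantly on
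$Y_1\otimes\dots\otimes Y_m\otimes\ell$. Hence $\cA$ is a union of
finite-dimensional $\liep$-modules, each a quotient of the restriction
of a finite-dimensional $\lieg$-module. In particular, nilpotent
elements of $\liep$ act locally nilpotently on $\cA$.

\begin{lemma}\label{lem.eval}
If a local automorphism has isotropy $e^Z$ at $b_0$, with $Z\in\liep$
nilpotent, then every function in $\tilde Z\cA$ vanishes at $b_0$.
\end{lemma}

\begin{proof}
For $a\in\cA$, the function $t\mapsto a(b_0e^{tZ})$ is a polynomial.
Invariance of $a$ makes it periodic, so it is constant.
\end{proof}

The next proposition is an identity valid in every geometry; no
automorphism is involved.

\begin{proposition}\label{prop.key}
Let $(Z,A,X)$ be a triple with $Z,A\in\liep$, and let $\liep_X$ be the
subalgebra generated by $\liep$ and $X$. For $Y\in\liep_X$, the
components of $\ka(Y,\cdot)$ and all their iterated derivatives lie in
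$\tilde Z\cA$. If $\liep_X=\lieg$, then $\cA_+\subset\tilde Z\cA$.
\end{proposition}

\begin{proof}
Put $\cD=\bigcap_N\tilde Z^N\cA$. Let $T$ be one of the operators
$\tilde Y$, or multiplication by an element of $\cA$. Then
$(\ad\tilde Z)^rT=0$ for some $r$, and the identity
$$
T\tilde Z^N=\sum_j\binom Nj\tilde Z^{N-j}\,(-\ad\tilde Z)^j(T)
$$
gives $T\tilde Z^N\cA\subset\tilde Z^{N-r}\cA$. So $\cD$ is an ideal of
$\cA$, stable under every $\tilde Y$. It therefore suffices to show that
$\ka(Y,Y')\in\cD\otimes\lieg$ for $Y\in\liep_X$ and $Y'\in\lieg$.

Let $\cV$ be the space of vector fields $W$ on $B$ with
$\om(W)\in\cA\otimes\lieg$, and let $\cV_0$ consist of those with
$\om(W)\in\cD\otimes\lieg$. By \eqref{eq.basic}, $\cV$ is a Lie algebra
and $\cV_0$ is an ideal. We have
$\om([\tilde Z,W])=\tilde Z\om(W)+[Z,\om(W)]$, and $\ad Z$ is nilpotent
on $\lieg$, so
\begin{equation}\label{eq.divisible}
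\bigcap_N(\ad\tilde Z)^N\cV\subset\cV_0 .
\end{equation}
Since $Z,A\in\liep$, the fields $\tilde Z,\tilde A,\tilde X$ satisfy the
relations of a triple, whatever the curvature is. Thus $\cV$ is an
$\algsl_2$-module. We denote the three operators on it by $Z,A,X$.

Let $Y\in\lieg$ be a lowest weight vector, so that $[X,Y]=0$ and
$[A,Y]=-mY$ with $m\geq0$. Let $V\subset\cV$ be the submodule generated
by $\tilde Y$. The field $Z^i\tilde Y$ is the $\om$-constant field of
$(\ad Z)^iY$. It has weight $-m+2i$, and it vanishes for $i>m$. The
submodules generated by these fields form a finite filtration of $V$.
Each successive quotient is generated by a highest weight vector, of
some weight $\mu$ with $|\mu|\leq m$. Hence the Casimir operator
$C=A^2-2A+4ZX$ satisfies
$$
\prod_{|\mu|\leq m}\bigl(C-\mu(\mu+2)\bigr)=0\quad\text{on }V .
$$
On the weight space $V^{[-n]}$ we have $4ZX=C-n(n+2)$. If $n>m$, then
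$n(n+2)$ is none of the numbers $\mu(\mu+2)$. So $ZX$ is invertible on
$V^{[-n]}$, and $V^{[-n]}=ZV^{[-n-2]}$. Iterating and using
\eqref{eq.divisible}, we get $V^{[-n]}\subset\cV_0$ for all $n>m$. The
field $[\tilde X,\tilde Y]$ has weight $-m-2$, and its value under $\om$
is $-\ka(X,Y)$. Therefore $\ka(X,Y)\in\cD\otimes\lieg$.

For any $Y'\in\lieg$, equivariance of $\ka$ and $\ka(A,\cdot)=0$ give
$$
\ka(X,[Z,Y'])=\tilde Z\,\ka(X,Y')+[Z,\ka(X,Y')].
$$
The lowest weight vectors generate $\lieg$ under $\ad Z$, so
$\ka(X,Y')\in\cD\otimes\lieg$ for all $Y'$.

Finally, consider the set of $Y\in\lieg$ such that
$[\tilde Y,\tilde Y']\equiv\widetilde{[Y,Y']}$ modulo $\cV_0$ for all
$Y'$. It contains $\liep$ and $X$, and it is a subalgebra by the Jacobi
identity in $\cV/\cV_0$. Hence it contains $\liep_X$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm.maximal}]
Let the isotropy at $b_0$ be $e^Z$, where $Z=Z_i+\dots+Z_k$ with
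$Z_j\in\lieg_j$, $i>0$ and $Z_i\neq0$. Choose a triple $(Z_i,A,X)$ with
$A\in\lieg_0$ and $X\in\lieg_{-i}$. By maximality $\liep_X=\lieg$, so
$\cA_+\subset\tilde Z_i\cA$.

Grade $\cA$ by the eigenvalues of $-\tilde E$. A homogeneous component
of $\ka$ has degree equal to its homogeneity, and for $Y\in\lieg_j$ the
operator $\tilde Y$ lowers degrees by $j$. By \eqref{eq.basic},
derivatives along $\liep$ can be moved to the right and absorbed into
$\ell$. So $\cA_+$ is generated by derivatives of components of $\ka$
along $\lieg_-$. By regularity, it lies in positive degrees.

We show by induction on $d$ that each $a\in\cA_+$ of degree $d$ vanishes
at $b_0$. Write $a=\tilde Z_ia'$ with $a'$ of degree $d+i$. Then
$$
a=\tilde Za'-\sum_{j>i}\tilde Z_ja' .
$$
The first term vanishes at $b_0$ by lemma \ref{lem.eval}. The others lie
in $\cA_+$ and have degree less than $d$, so they vanish at $b_0$ too.
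\end{proof}

\begin{remark}
Maximality cannot be dropped, by the path geometry of
\cite[prop.~5.3.2]{KT1}. For arbitrary $\liep$ and homogeneous isotropy
$Z$, proposition \ref{prop.key} still shows that an analytic geometry
satisfies $\ka(Y,\cdot)=0$ for all $Y$ in the strictly larger parabolic
subalgebra $\liep_X$.
\end{remark}

\subsection{Dominant isotropy}

\begin{lemma}\label{lem.dominant}
Let $(Z,A,X)$ be a triple with $Z$ dominant. Then $A\in\liep$, the
eigenvalues of $A$ on $\lieg/\liep$ are nonpositive, and
$\liep_X=\lieg$.
\end{lemma}

\begin{proof}
For $Y\in\liep_+\subset\lieq_Z$, the map $\ad Y$ preserves the
filtration by the spaces $\oplus_{l\geq j}\lieg^{[l]}$. It is nilpotent
on the successive quotients, where $\ad A$ is scalar. So
$\operatorname{tr}(\ad A\,\ad Y)=0$, and $A\in\liep_+^\perp=\liep$. The
claim on eigenvalues follows from $\lien_Z\subset\liep$.

Now $\liep_X$ contains the triple, so $\lieg/\liep_X$ is a
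finite-dimensional $\algsl_2$-module without positive weights. It is
therefore trivial, and $\liep_X$ contains $\lieg^{[j]}$ for all
$j\neq0$. These spaces generate a nonzero ideal, so $\liep_X=\lieg$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm.main} (1)]
Lemmas \ref{lem.eval} and \ref{lem.dominant} and proposition
\ref{prop.key} show that $\ka$ vanishes to infinite order at every point
where the isotropy is the exponential of a dominant element. This
applies to $b_0$. We will find an open set of orbits that converge to
such points at a polynomial rate.

\emph{Lifting curves.} Let $\ph$ be defined over $U$. Fix an inner
product on $\lieg$. It defines Riemannian metrics on $G$ and $B$ through
the Maurer--Cartan form and $\om$. Choose $\delta>0$ so that the closed
$\delta$-ball about $b_0$ is compact and lies in a coordinate chart
inside $\pi^{-1}(U)$. Call a piecewise smooth curve $\gamma$ in $G$
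\emph{short} if it starts at $1$ and has length less than $\delta$. It
then has a unique lift $\hat\gamma$ in this ball, starting at $b_0$,
with $\om(\hat\gamma')=\gamma^{-1}\gamma'$. By Gronwall's inequality,
the endpoint of $\hat\gamma$ is a Lipschitz function of
$\gamma^{-1}\gamma'\in L^1$.

Suppose $\gamma_0,\dots,\gamma_N$ are short, and that
$p_n(r)=\gamma_n(r)^{-1}e^{nZ}\gamma_0(r)$ lies in $P$ for all $n$ and
$r$. The curve $c_n=\hat\gamma_np_n$ lies over $U$, starts at
$b_0e^{nZ}$, and satisfies $\om(c_n')=\gamma_0^{-1}\gamma_0'$. So
$\ph\circ c_n$ and $c_{n+1}$ solve the same initial value problem, and
\begin{equation}\label{eq.iterate}
\ph^n(\hat\gamma_0(r))=\hat\gamma_n(r)\,p_n(r),\qquad 0\leq n\leq N .
\end{equation}

\emph{A family of short curves.} Choose a triple $(Z,A,X)$. A
computation in $SL(2,\BR)$ gives, for $s,t\geq0$,
\begin{equation}\label{eq.sl2}
e^{tZ}e^{sX}=e^{\frac{s}{1+st}X}\,e^{\log(1+st)A}\,e^{\frac{t}{1+st}Z}.
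\end{equation}
Fix $s>0$ with $s|X|<\delta/2$. For $n\geq0$ put
$$
s_n=\frac{s}{1+sn},\qquad a_n=e^{\log(1+sn)A},\qquad
u_n=e^{-\frac{1}{s(1+sn)}Z}.
$$
Then $a_n,u_n\in P$, and \eqref{eq.sl2} gives
$e^{nZ}e^{sX}u_0=e^{s_nX}a_nu_n$.

Let $\liem$ be an $\ad A$-invariant complement to $\liep$, so that
$Y\mapsto e^YP$ is a chart of $G/P$ near $0\in\liem$. For small
$Y\in\liem$ and $r\in[0,1]$, define $Y_n(r)\in\liem$ by
$u_ne^{rY}P=e^{Y_n(r)}P$. The $u_n$ lie in a compact subset of $P$, and
they tend to $1$ at rate $O(1/n)$. Hence, in the $C^1$ norm on $[0,1]$,
we have $Y_n=O(|Y|)$ uniformly in $n$, and $Y_n(r)=rY+O(1/n)$. By lemma
\ref{lem.dominant}, the operators $\Ad(a_n)$ on $\liem$ converge at rate
$O(1/n)$ to the projection $Y\mapsto Y^{[0]}$ onto
$\liem\cap\lieg^{[0]}$.

Define $\gamma_n:[0,2]\to G$ by
$$
\gamma_n(r)=e^{\frac{rs}{1+rsn}X},\qquad
\gamma_n(1+r)=e^{s_nX}\,e^{\Ad(a_n)Y_n(r)},\qquad 0\leq r\leq1 .
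$$
If $Y$ is small enough, depending on $s$, then all the $\gamma_n$ are
short. The identities above give $e^{nZ}\gamma_0(r)\in\gamma_n(r)P$ on
$[0,2]$, so \eqref{eq.iterate} holds for every $n$. The Lipschitz
estimate gives
$$
\operatorname{dist}(\hat\gamma_n(2),b_\infty)=O(1/n),\qquad
\text{where } b_\infty=\exp(b_0,Y^{[0]}).
$$

\emph{Vanishing of the curvature.} Put $Z_r=\Ad(e^{-rY^{[0]}})Z$. It
lies in $\lieg^{[2]}\subset\liep$, and
$e^Ze^{rY^{[0]}}=e^{rY^{[0]}}e^{Z_r}$. Applying \eqref{eq.iterate} with
$N=1$ and both curves equal to $r\mapsto e^{rY^{[0]}}$, we get
$\ph(b_\infty)=b_\infty e^{Z_1}$. The element $Z_1$ need not lie in
$\liep_+$. However, it belongs to a triple with the same $A$, so it is
dominant. Thus $\ka$ vanishes to infinite order at $b_\infty$, and
$\ka(\hat\gamma_n(2))=O(n^{-j})$ for every $j$.

The elements $\gamma_n(2)$ are bounded and $\Ad(e^{nZ})$ is polynomial
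in $n$. So $\Ad(p_n(2))^{\pm1}$ grows at most polynomially. By
\eqref{eq.iterate},
$$
\ka(\hat\gamma_0(2))=p_n(2)^{-1}\cdot\ka(\hat\gamma_n(2))\longrightarrow0,
$$
and hence $\ka(\hat\gamma_0(2))=0$.

The map $Y\mapsto\pi(\hat\gamma_0(2))$ is smooth and sends $0$ to
$\sigma(s)=\pi(\exp(b_0,sX))$. Its derivative at $0$ is the isomorphism
$\liem\to\lieg/\liep$ induced by $\Ad(u_0)$. The geometry is therefore
flat on a neighborhood of $\sigma(s)$ for every small $s>0$. Since
$\sigma(s)\to\pi(b_0)$ as $s\to0$, the proof is complete.
\end{proof}

\subsection{Invariant deformations}

In this subsection $G$ is the adjoint group and $P$ is the normalizer of
$\liep$. Then $\cF=G/P$ is the compact connected manifold of conjugates
of $\liep$, with base point $o$. For other choices of $(G,P)$, the
examples below pull back along the covering of $\cF$ by a component of
$G/P$. We regard $Z\in\liep$ as a vector field on $\cF$.

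\begin{definition}
Let $M\subset\cF$ be open. An open set $\Omega\subset M$ is
\emph{covered by tubes} if each of its points lies on a hypersurface $D$
transverse to $Z$ with the following two properties. The maximal local
flow of $Z$ in $M$ maps its domain over $D$ injectively into $\Omega$.
Each compact subset of $D$ sweeps out a closed subset of $M$.
\end{definition}

In this situation, take a germ at $x\in\Omega$ of a $Z$-invariant
section of a homogeneous vector bundle. It extends to a $Z$-invariant
section over $M$ with support in $\Omega$: cut it off on $D$, transport
it by the flow, and extend by zero.

\begin{proposition}\label{prop.deform}
Suppose $\dim\cF\geq2$. Let $M$ be a connected open neighborhood of $o$,
and let $\Omega\subset M$ be covered by tubes. Then $M$ carries a
regular geometry that is flat on no nonempty open subset of $\Omega$,
and for which $Z$ is a Killing field with isotropy $Z$ at $o$. If the
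grading is a contact grading and $\lieg\not\cong\algsp(2n+2,\BR)$, the
geometry can be chosen normal.
\end{proposition}

\begin{proof}
In each case we define a complete metrizable space $\cE$ of
$Z$-invariant deformations. For a nonempty open set $O\subset\Omega$,
let $\cE_O$ consist of the deformations that are flat on $O$. We show
that $\cE_O$ is closed with empty interior. Baire's theorem, applied to
a countable basis of such sets $O$, then gives the result.

\emph{The general case.} Let $\cE$ be the Fr\'echet space of
$Z$-invariant, horizontal, $P$-equivariant one-forms $S$ on $G|_M$ with
values in $\liep_+$. Adding $S$ to the Maurer--Cartan form gives a
Cartan connection. It is regular because $S$ has positive homogeneity
\cite[prop.~3.1.10]{CS}. The field $Z$ is Killing, and its isotropy at
$o$ is unchanged because $S$ is horizontal. Clearly $\cE_O$ is closed.

Given $S\in\cE_O$ and $x\in O$, choose an invariant function $f$ with
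$f(x)=0$ and $df_x\neq0$. Choose $S'\in\cE$ that is nonzero on $Z$ at
$x$. Over $x$, the curvature form of $S+\epsilon fS'$ is
$\epsilon\,df\wedge S'$. This is nonzero for $\epsilon\neq0$, since
$df(Z)=0$. So $\cE_O$ has empty interior.

\emph{The contact case.} Let $H$ be the contact distribution of the
model, of rank $2n$. Since $\lieg$ is not symplectic, regular normal
geometries are equivalent to $G_0$-structures on a contact distribution
\cite[thm.~3.1.14 and sec.~4.2]{CS}. Let $\cE$ be the space of
$Z$-invariant symplectic automorphisms $S$ of $H|_M$ that agree with the
identity to infinite order on $M\setminus\Omega$, with the $C^\infty$
topology. Applying $S$ to the frames of the model gives a $Z$-invariant
$G_0$-structure. The normal Cartan connection is built from finitely
many derivatives of this structure. Hence $\cE_O$ is closed, and the
isotropy at $o\notin\Omega$ is unchanged.

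The analytic field $Z$ is transverse to $H$ on a dense set. Choose a
point $x\in O$ in this set. Near $x$, the field $Z$ is the Reeb field of
a contact form $\theta$, and the local orbit space $N$ is symplectic of
dimension $2n$. Invariant $G_0$-structures near $x$ are the sections of
a bundle over $N$. Its fiber dimension $d$ is the codimension of the
proper reductive subalgebra $\lieg_0\cap\algsp(2n,\BR)$ in
$\algsp(2n,\BR)$, so $d\geq2$. The $j$-jets of such sections at the
image of $x$ form a manifold $J^j$ of dimension $d\binom{2n+j}{2n}$.

A flat invariant structure near $x$ is the pullback of the model by a
contact germ $\chi$ that sends $x$ to $o$. It carries $Z$ to some
$Z'\in\lieg$ transverse to $H_o$. By Darboux's theorem, a contact germ
$\chi_{Z'}$ with these two properties exists for each such $Z'$, and
locally it can be chosen to depend smoothly on $Z'$. Then
$\chi=\chi_{Z'}\circ\psi$, where $\psi$ fixes $x$ and preserves
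$\theta$. The $j$-jet of the structure depends only on $Z'$ and on the
$(j+1)$-jet of the symplectic germ that $\psi$ induces on $N$. The
latter jets form a Lie group of dimension less than
$\binom{2n+j+2}{2n}$, as one sees by counting Hamiltonians. For large
$j$,
$$
\dim\lieg+\binom{2n+j+2}{2n}<d\binom{2n+j}{2n},
$$
so the jets of flat structures have measure zero in $J^j$.

Now let $S\in\cE$. Consider the deformations $e^{S'}S$, where $S'$ is a
small invariant section of $\algsp(H)$ supported in a tube. They realize
all points of $J^j$ near the jet of the structure defined by $S$. So
$\cE_O$ has empty interior.
\end{proof}

\begin{lemma}\label{lem.dynamics}
Let $Z\in\liep$ be nonzero and nilpotent, and put
$F=\{\liep'\in\cF:\lien_Z\subset\liep'\}$. Then $F$ is a closed, nowhere
dense set of fixed points. Let $\Omega$ be the set of points of
$\cF\setminus F$ having a neighborhood on which $e^{tZ}$ tends uniformly
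to $F$ as $|t|\to\infty$. Then $\Omega$ is open, invariant and dense,
and it is covered by tubes in $\cF\setminus F$.
\end{lemma}

\begin{proof}
The first claim holds because $Z\in\lien_Z$ and the flow is analytic and
nontrivial. Clearly $\Omega$ is open and invariant.

Take a triple $(Z,A,X)$. Choose a maximal split abelian subalgebra
containing $A$, and positive restricted roots that are nonnegative on
$A$. Let $\liep'$ be the corresponding standard conjugate of $\liep$,
with $\lieg=\lieg'_-\oplus\liep'$. Then $\liep'\in F$, and $A$ has
nonpositive eigenvalues on $\lieg'_-$. On the open dense Bruhat cell
$\Omega'=\exp(\lieg'_-)\liep'$ we therefore have
$$
e^{\tau A}e^Y\liep'\longrightarrow e^{Y^{[0]}}\liep'\in F
\qquad\text{as }\tau\to+\infty,
$$
locally uniformly in $Y$. Let $w\in G$ be the image of
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ under the
homomorphism defined by the triple. In $SL(2,\BR)$ one checks that
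$$
e^{tZ}=e^{X/t}\,e^{\log|t|\,A}\,w^{\pm1}e^{X/t}\qquad\text{for }\pm t>0 .
$$
So $\Omega$ contains the dense set
$(w^{-1}\Omega'\cap w\Omega')\setminus F$.

For compact sets $C\subset\Omega$ and $C'\subset\cF\setminus F$, we have
$e^{tZ}C\cap C'=\emptyset$ for large $|t|$. Hence the flow on $\Omega$
is free and proper, so it has slices. The same property shows that
compact subsets of $\Omega$ sweep out closed subsets of
$\cF\setminus F$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm.main} (2)]
Since $Z$ is not dominant, $o\notin F$. Also $\dim\cF\geq2$, since for
$\algsl(2,\BR)$ every nonzero nilpotent element of $\liep$ is dominant.
Let $M$ be the component of $\cF\setminus F$ containing $o$. The flow is
complete on $M$. Apply proposition \ref{prop.deform} to the dense open
subset $\Omega\cap M$. For the last assertion, the excluded case
$\algsp(2n+2,\BR)$ does not occur, by lemma \ref{lem.contact} below.
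\end{proof}

\section{Applications}\label{sec.applications}

\subsection{Irreducible geometries and trivial differentials}

A geometry is \emph{irreducible} if $k=1$. Examples are projective,
conformal, almost quaternionic, almost Lagrangean and almost spinorial
structures, and almost-Grassmannian structures of every type $(m,n)$.

\begin{theorem}\label{thm.irreducible}
Suppose that either
\begin{enumerate}
\item $x_0$ is a higher order fixed point of a local automorphism of an
irreducible geometry, or
\item a nonzero Killing field of a geometry of any type has vanishing
first jet at $x_0$.
\end{enumerate}
Then the curvature vanishes to infinite order at $x_0$, and the geometry
is flat on an open set with $x_0$ in its closure.
\end{theorem}

\begin{proof}
If $0\neq Z\in\liep_+$ commutes with $\liep_+$, then
$\liep_+\subset\ker\ad Z\subset\lieq_Z$, so $Z$ is dominant. In case (1)
this applies because $\liep_+$ is abelian.

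In case (2), the isotropy $Z$ is nonzero and satisfies
$[Z,\lieg]\subset\liep$. Its $\lieg_0$-component acts trivially on
$\lieg_-$, so $Z\in\liep_+$. Invariance of the Killing form gives
$[Z,\liep_+]=0$. In both cases, apply theorem \ref{thm.main}.
\end{proof}

\subsection{Parabolic contact structures}

Here $k=2$, the spaces $\lieg_{\pm2}$ are lines, and the bracket
$\lieg_1\times\lieg_1\to\lieg_2$ is nondegenerate. We begin with the
algebra.

\begin{lemma}\label{lem.contact}
A nonzero element $Z=Z_1+Z_2$ of $\liep_+$ is dominant if and only if
$$
Z_1=0\qquad\text{or}\qquad [Z_1,[Z_1,\lieg_{-2}]]\neq0 .
$$
This always holds for $\mathfrak{su}(p+1,q+1)$ and $\algsp(2n+2,\BR)$.
For $\algsl(n+2,\BR)$ it fails exactly when $Z_1$ is a nonzero element
of one of the two irreducible summands of $\lieg_1$.
\end{lemma}

\begin{proof}
If $Z_1=0$, then $Z$ commutes with $\liep_+$ and is dominant. Otherwise
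$Z$ is conjugate to $Z_1$ under $\exp(\lieg_1)$, and we may assume
$Z=Z_1$. Take a triple with $A\in\lieg_0$ and $X\in\lieg_{-1}$, and let
$c$ be the eigenvalue of $A$ on $\lieg_2$. The line $\lieg_{-2}$
consists of lowest weight vectors of weight $-c$. So $c\geq0$, and
$(\ad Z)^2\lieg_{-2}\neq0$ if and only if $c\geq2$.

An eigenvector of $A$ in $\lieg_1$ that commutes with $Z$ has
nonnegative eigenvalue. One that does not commute with $Z$ has
eigenvalue $c-2$, and such eigenvectors exist by nondegeneracy. Thus $Z$
is dominant if and only if $c\geq2$.

In the three matrix algebras, use blocks in which the first and last
have size one. Then $Z_1$ has a row $z$ in position $(1,2)$ and a column
$z'$ in position $(2,3)$. A generator $W$ of $\lieg_{-2}$ has a scalar
$w$ in position $(3,1)$. The matrix $[Z_1,[Z_1,W]]$ is block diagonal
with entries $zz'w$, $-2z'wz$ and $wzz'$. It vanishes exactly when $z=0$
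or $z'=0$. In the unitary and symplectic cases, $z'=0$ if and only if
$z=0$.
\end{proof}

Theorems \ref{thm.main} and \ref{thm.maximal} now give the following.
For part (2), note that $\liep$ is maximal for every contact grading
except that of $\algsl(n+2,\BR)$.

\begin{theorem}\label{thm.contact}
Fix a contact grading and $0\neq Z=Z_1+Z_2\in\liep_+$.
\begin{enumerate}
\item A higher order fixed point with isotropy $e^Z$ forces every
regular normal geometry to be flat on an open set with that point in its
closure if and only if $Z_1=0$ or $[Z_1,[Z_1,\lieg_{-2}]]\neq0$.
\item If $\lieg\not\cong\algsl(n+2,\BR)$, then every real-analytic
regular geometry with a higher order fixed point is flat.
\end{enumerate}
\end{theorem}

In a split form, a long root vector in $\lieg_1$ violates the condition
in (1). So for $G_2$-contact structures, for example, the same isotropy
forces an analytic structure to be flat and occurs in a smooth structure
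that is flat on no open set.

\begin{example}\label{ex.lagrange}
A Killing field of a Lagrangean contact structure can have vanishing
first jet at a point that has no flat neighborhood. Let
$\lieg=\algsl(n+2,\BR)$, and let $M\subset\cF$ be the open cell of
incident pairs of a point $[1:x:a]$ and a hyperplane $[b:y:1]$. Here
$x,y\in\BR^n$ and $a+b+x\cdot y=0$. The elementary matrix $Z$ spanning
$\lieg_2$ has the local flow
$$
(x,a,y,b)\mapsto\Bigl(\frac{x}{1+ta},\frac{a}{1+ta},
\frac{y}{1-tb},\frac{b}{1-tb}\Bigr).
$$
The open set $\Omega=\{ab>0\}$ has $o$ in its closure. Each orbit in
$\Omega$ meets $\{a=b\}$ once, transversally. It is defined on a bounded
time interval, at whose ends $a$ or $b$ becomes infinite, locally
uniformly in the orbit. So $\Omega$ is covered by tubes, and proposition
\ref{prop.deform} gives the required normal geometry.
\end{example}

\subsection{Partially integrable almost CR structures}

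These structures, always taken to be Levi-nondegenerate, are the regular
normal geometries for the contact grading of $\mathfrak{su}(p+1,q+1)$.

\begin{theorem}\label{thm.cr}
\hfill
\begin{enumerate}
\item Let $x_0$ be a higher order fixed point of a local automorphism of
a partially integrable almost CR manifold. Then the curvature vanishes
to infinite order at $x_0$, and identically on an open set with $x_0$ in
its closure. If the structure is real-analytic, it is flat.
\item There is a connected, smooth, Levi-nondegenerate real hypersurface
in an open subset of ${\bf CP}^3$ with a one-parameter group of
automorphisms having a higher order fixed point, no neighborhood of
which is flat.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from lemma \ref{lem.contact} and theorem
\ref{thm.main}.

For (2), use coordinates $[a_1:a_2:b_1:b_2]$ and the Hermitian form
$h=\Imag(a_1\bar b_1+a_2\bar b_2)$. The flow
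$$
\ph^t[a_1:a_2:b_1:b_2]=[a_1+tb_2:a_2+tb_1:b_1:b_2]
$$
preserves $h$. On the quadric $\{h=0\}$ it has a higher order fixed
point at $x_0=[1:0:0:0]$, with null isotropy in $\lieg_1$. In the chart
$b_1=1$, put $\zeta=b_2$, $u=a_1-a_2\zeta$ and $y=\Imag a_2$. In the
coordinates $(\zeta,u,a_2)$ the flow is translation of $\re a_2$, and
$h=\Imag u+2y\re\zeta$.

Let $f(\zeta,u,y)$ be a smooth real function, supported in
$|\zeta|,|u|,|y|\leq1$ and equal to $|\zeta|^4$ near the origin. For
$j\geq1$ put $f_j=f(\zeta,u-3j,y)$. These functions are
$\ph^t$-invariant and have disjoint supports. Outside the chart, the
support of each $f_j$ accumulates only on the disc of fixed points
$$
K=\{[\zeta:1:0:0]\ :\ |\zeta|\leq1\},
$$
which does not contain $x_0$. So $|b_1|^2f_j$ extends by zero to a
smooth homogeneous function of bidegree $(1,1)$ over
${\bf CP}^3\setminus K$. Define
$$
M=\Bigl\{h=\sum_j\epsilon_j|b_1|^2f_j\Bigr\}\subset{\bf CP}^3\setminus K .
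$$

Choose $\epsilon_j>0$ so small that the sum converges locally in
$C^\infty$, and that in the chart $M$ is a Levi-nondegenerate graph
expressing $\Imag u$ in terms of the other real coordinates. The second
requirement can be met because each support is compact modulo the flow.
Outside the supports the sum vanishes to infinite order, so there $M$
agrees with the quadric to infinite order. Thus $M$ is a smooth
Levi-nondegenerate hypersurface. It is connected because the graph is
dense in it. It is invariant under $\ph^t$ for all $t$, and $x_0$ is a
higher order fixed point.

The points $x_j=[3j:0:1:0]$ lie in $M$ and tend to $x_0$. Near $x_j$,
the equation of $M$ is
$$
\Imag(a_1-3j)=\Imag(\zeta\bar a_2)+\epsilon_j|\zeta|^4 .
$$
The quartic term is nonzero and trace-free for the Levi form. This is a
Chern--Moser normal form with nonzero curvature \cite{ChM}, so $M$ is
not flat near any $x_j$.
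\end{proof}

\subsection{Normal forms for conformal vector fields}

Proposition \ref{prop.key} also applies to singularities with nontrivial
linear part. For conformal structures of signature $(p,q)$ with
$p+q\geq3$, we have $\lieg=\mathfrak{so}(V)$ with $V=\BR^{p+1,q+1}$. The
subalgebra $\liep$ is the stabilizer of a null line $\BR v$, and it is
maximal.

\begin{lemma}\label{lem.conformal}
Let $W\in\liep$, with nilpotent Jordan component $Z$. Either $W$ is
conjugate under $P$ into $\lieg_0$, or there is a triple $(Z,A,X)$ with
$Z,A\in\liep$ and $X\notin\liep$.
\end{lemma}

\begin{proof}
Write $Wv=cv$, so that $Zv=0$. Suppose first that $v\notin\im(W-c)$.
Since $\im(W-c)^\perp=\ker(W+c)$, there is $v'\in\ker(W+c)$ with
$\langle v,v'\rangle\neq0$. If $c\neq0$, then $v'$ is null. If $c=0$, we
can make it null by adding a multiple of $v$. Thus $W$ preserves a null
line not orthogonal to $v$, and it is conjugate into $\lieg_0$.

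Now suppose $v\in\im(W-c)$. Then $v\in\ker Z\cap\im Z$. For any triple
$(Z,A,X)$, we can therefore write $v=v_m+v_{m+1}+\cdots$, where $v_j$ is
zero or a highest weight vector of weight $j$, with $v_m\neq0$ and
$m\geq1$. Suppose $v\neq v_m$, and let $j>m$ be least with $v_j\neq0$.

Define an endomorphism $T_0$ of $V$ that vanishes on an invariant
complement of the submodule generated by $v_m$, by
$T_0(Z^iX^mv_m)=\lambda Z^iX^mv_j$. Choose $\lambda$ so that
$T_0v_m=v_j$. Both $T_0$ and its adjoint $T_0^*$ commute with $Z$ and
raise weights by $j-m$. Distinct isotypic components are orthogonal, so
$T_0^*$ takes values in the isotypic component of highest weight $m$.
Hence $T_0^*v_m=0$. Put $T=T_0-T_0^*\in\lieg$. Then $T$ commutes with
$Z$, and $e^{-T}v-v_m$ has only components of weight greater than $j$.

Conjugate the triple by $e^T$ and repeat. After finitely many steps, $v$
is a highest weight vector of weight $m\geq1$. Then $A\in\liep$, and
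$Xv\notin\BR v$.
\end{proof}

\begin{theorem}\label{thm.conformal}
Let $\eta$ be a conformal vector field vanishing at a point $x_0$ of a
connected pseudo-Riemannian manifold of dimension at least three and
arbitrary signature. Then $\eta$ is linearizable at $x_0$, or the Cartan
curvature vanishes to infinite order at $x_0$. If the metric is
real-analytic, then $\eta$ is analytically linearizable or the metric is
conformally flat.
\end{theorem}

\begin{proof}
Let $W$ be the isotropy of $\eta$ at $b_0$. In the first case of lemma
\ref{lem.conformal}, we may change $b_0$ so that $W\in\lieg_0$. For
small $t$ and small $Y\in\lieg_-$, the lifted flow then satisfies
$$
\ph^t\exp(b_0,Y)=\exp(b_0,\Ad(e^{tW})Y)\,e^{tW}.
$$
So $\eta$ is linear in the normal chart $Y\mapsto\pi(\exp(b_0,Y))$,
which is analytic if the metric is.

In the second case, $\liep_X=\lieg$ by maximality, and proposition
\ref{prop.key} gives $\cA_+\subset\tilde Z\cA$. On each
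finite-dimensional $\liep$-submodule of $\cA$, the operator $\tilde Z$
is the nilpotent part of $\tilde W$. It is thus a polynomial in
$\tilde W$ without constant term, and $\cA_+\subset\tilde W\cA$. The
lift of $\eta$ annihilates $\cA$ and equals $\tilde W$ at $b_0$.
Therefore all of $\cA_+$ vanishes at $b_0$.
\end{proof}

In the analytic case, both alternatives make $\eta$ locally conjugate to
the vector field that its isotropy generates on the model. This answers
\cite[question 1.1]{FM} affirmatively for analytic metrics of every
signature.

\begin{thebibliography}{99}

\bibitem{B} V.~K. Beloshapka, \emph{On the dimension of the group of
automorphisms of an analytic hypersurface}, Math. USSR-Izv. 14 (1980),
223--245.

\bibitem{CM} A.~\v Cap and K.~Melnick, \emph{Essential Killing fields of
parabolic geometries}, Indiana Univ. Math. J. 62 (2013);
arXiv:1208.5510.

\bibitem{CM2} A.~\v Cap and K.~Melnick, \emph{$C^1$ deformations of
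almost-Grassmannian structures with strongly essential symmetry},
arXiv:1902.01801.

\bibitem{CS} A.~\v Cap and J.~Slov\'ak, \emph{Parabolic Geometries I:
Background and General Theory}, Math. Surveys Monogr. 154, Amer. Math.
Soc., 2009.

\bibitem{ChM} S.~S. Chern and J.~K. Moser, \emph{Real hypersurfaces in
complex manifolds}, Acta Math. 133 (1974), 219--271.

\bibitem{CMcG} D.~H. Collingwood and W.~M. McGovern, \emph{Nilpotent
Orbits in Semisimple Lie Algebras}, Van Nostrand Reinhold, 1993.

\bibitem{E} J.~W. Erickson, \emph{Holonomy of parabolic geometries near
isolated higher-order fixed points}, SIGMA 22 (2026), 084;
arXiv:2406.05497.

\bibitem{F1} C.~Frances, \emph{Causal conformal vector fields, and
singularities of twistor spinors}, Ann. Global Anal. Geom. 32 (2007),
277--295.

\bibitem{F2} C.~Frances, \emph{Local dynamics of conformal vector
fields}, Geom. Dedicata 158 (2012), 35--59.

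\bibitem{FM} C.~Frances and K.~Melnick, \emph{Formes normales pour les
champs conformes pseudo-riemanniens}, Bull. Soc. Math. France 141
(2013); arXiv:1008.3781.

\bibitem{KT1} B.~Kruglikov and D.~The, \emph{The gap phenomenon in
parabolic geometries}, J. Reine Angew. Math. 723 (2017), 153--215.

\bibitem{KT2} B.~Kruglikov and D.~The, \emph{Jet-determination of
symmetries of parabolic geometries}, Math. Ann. 371 (2018);
arXiv:1604.07149.

\bibitem{L} A.~V. Loboda, \emph{On local automorphisms of real analytic
hypersurfaces}, Math. USSR-Izv. 18 (1982), 537--559.

\bibitem{MN} K.~Melnick and K.~Neusser, \emph{Strongly essential flows
on irreducible parabolic geometries}, Trans. Amer. Math. Soc. 368
(2016); arXiv:1410.4647.

\bibitem{NO} T.~Nagano and T.~Ochiai, \emph{On compact Riemannian
manifolds admitting essential projective transformations}, J. Fac. Sci.
Univ. Tokyo Sect. IA Math. 33 (1986), 233--246.

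\end{thebibliography}

\end{document}
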